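\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\D}{\mathbb{D}}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\En}{\mathbf{E}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\Lf}{\mathcal{L}}
\newcommand{\pt}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Mod}{\operatorname{mod}}
\newcommand{\Mob}{\operatorname{M\ddot{o}b}}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\Real}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Equivariant quasiconformal extensions]{The Optimal Exponent for Equivariant Quasiconformal Extensions}
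\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h$ be a homeomorphism of the circle which has a $K$-quasiconformal extension to the disc, and which conjugates a Fuchsian group $\Gamma$ to another Fuchsian group. Tukia, and Douady and Earle, showed that $h$ has a $\Gamma$-equivariant extension whose dilatation is bounded in terms of $K$. We determine the optimal exponent in this bound. There is always an equivariant extension of dilatation at most $CK^2$, where $C$ is an absolute constant, and the exponent $2$ cannot be lowered for any closed surface group. The upper bound depends only on how $h$ and $h^{-1}$ distort quadrilaterals, so it also gives a sharp form of the Beurling--Ahlfors theorem. We show further that the translation length of a pseudo-Anosov map on the universal Teichm\"uller space is exactly half of its translation length on the Teichm\"uller space of the surface.
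\end{abstract}

\maketitle

\section{Introduction}

A quasisymmetric homeomorphism $h$ of the circle $\pt\D$ has quasiconformal extensions to the disc $\D$. We let $K(h)$ be the least dilatation of such an extension. Let $\Gamma$ be a Fuchsian group. We call $h$ \textsl{$\Gamma$-compatible} if $\Gamma^h=h\Gamma h^{-1}$ consists of M\"obius transformations. In this case there is a second extremal problem, in which only those extensions $f$ compete that satisfy $fgf^{-1}=hgh^{-1}$ for all $g\in\Gamma$. We call them \textsl{equivariant}, and we let $K_\Gamma(h)$ be the least dilatation among them. Clearly $K(h)\le K_\Gamma(h)$. This paper is about how much larger $K_\Gamma(h)$ can be.

\begin{remark}
All homeomorphisms preserve orientation. A Fuchsian group is any discrete subgroup of the group $\Mob$ of conformal automorphisms of $\D$. It may be trivial or infinitely generated, and it may have torsion.
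\end{remark}

The two quantities define the Teichm\"uller metric $\tau$ of the universal Teichm\"uller space $\T(1)$, and the Teichm\"uller metric $\tau_\Gamma$ of $\T(\Gamma)\subset\T(1)$:
$$
\tau(h_1,h_2)=\tfrac12\log K(h_2h_1^{-1}),\qquad
\tau_\Gamma(h_1,h_2)=\tfrac12\log K_{\Gamma^{h_1}}(h_2h_1^{-1}).
$$
Tukia \cite{Tukia}, and Douady and Earle \cite{D-E}, proved that $K_\Gamma(h)$ is bounded by a function of $K(h)$. The bound in \cite{D-E} is exponential for large $K(h)$, and it is $K(h)^{3+\epsilon}$ when $K(h)$ is close to $1$. McMullen \cite{McMullen} proved Kra's theta conjecture, which implies that $K(h)<K_\Gamma(h)$ whenever $\D/\Gamma$ is a surface of finite area and $h$ is not M\"obius. So a loss is unavoidable, and the problem is to find its size.

\begin{remark}
The infinitesimal forms of the two metrics differ by a factor of at most $3$. A global inequality $\tau_\Gamma\le3\tau$ is also quoted in the literature (compare \cite[Section V.4]{Lehto}); we make no use of it. The earlier result closest to ours is due to Choi and Rafi \cite{C-R}, who compared the Teichm\"uller and Lipschitz metrics. Together with Wolpert's inequality for lengths, their theorem gives $\tau_\Gamma\le2\tau+C$ on the thick part of a finite dimensional Teichm\"uller space. That constant depends on the topology and on the thickness.
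\end{remark}

We find the optimal exponent for all Fuchsian groups at once.

\begin{theorem}\label{thm-main}
There is an absolute constant $C$ such that
$$
K_\Gamma(h)\le C\,K(h)^2
$$
for every Fuchsian group $\Gamma$ and every $\Gamma$-compatible $h$. If $\Gamma$ is cocompact and torsion free, then no inequality $K_\Gamma(h)\le C'K(h)^p$ with $p<2$ holds for all $\Gamma$-compatible $h$.
\end{theorem}

We do not determine the constant $C$. In particular, we do not know whether one can take $C=1$.

\subsection{Quadrilaterals}
For disjoint closed arcs $A,B\subset\pt\D$, let $\Mod(A,B)$ be the modulus of the family of curves in $\D$ that join $A$ to $B$.

\begin{definition}
We set $M(h)=\sup\{\Mod(hA,hB):\Mod(A,B)\le1\}$.
\end{definition}

Both $M(h)$ and $M(h^{-1})$ lie between $1$ and $K(h)$. Thus the next theorem is stronger than the first assertion of Theorem \ref{thm-main}.

\begin{theorem}\label{thm-quad}
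There is an absolute constant $C$ such that
$$
K_\Gamma(h)\le C\,M(h)\,M(h^{-1})
$$
for every Fuchsian group $\Gamma$ and every $\Gamma$-compatible $h$.
\end{theorem}

As far as we know, this is new even when $\Gamma$ is trivial. The estimates for the Beurling--Ahlfors extension \cite{B-A}, \cite{Lehtinen}, and for the Douady--Earle extension \cite{H-M}, are exponential in $M(h)$. Anderson and Hinkkanen \cite{A-H} showed that quadrilaterals do not compute $K(h)$ exactly. Theorem \ref{thm-quad} says that they compute it up to squaring, and the example in the appendix shows that the squaring is needed.

\subsection{The energy of a geodesic current}
We give $\D$ the hyperbolic metric $d$ of curvature $-1$. A \textsl{$\Gamma$-current} is a locally finite $\Gamma$-invariant Borel measure on the space of unoriented geodesics in $\D$ (see \cite{Bonahon}). A $\Gamma$-compatible map $h$ acts on geodesics through their endpoints, and it sends a $\Gamma$-current $\nu$ to a $\Gamma^h$-current $h_*\nu$.

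\begin{definition}
The density and the energy of a $\Gamma$-current $\nu$ are
$$
m_\nu(x)=\nu\{\gamma:d(x,\gamma)<1\},\qquad
\En_\Gamma(\nu)=\int_{\D/\Gamma}m_\nu(x)^2\,dx,
$$
where $dx$ is hyperbolic area.
\end{definition}

The supremum of $m_\nu$ is comparable to Thurston's norm on earthquake measures \cite{Thurston}, and the energy is the $L^2$ version of that norm. It is useful for two reasons. First, its distortion under $h$ can be estimated on the circle.

\begin{theorem}\label{thm-energy}
There is an absolute constant $C_1$ such that
$$
\En_{\Gamma^h}(h_*\nu)\le C_1M(h)M(h^{-1})\,\En_\Gamma(\nu)
$$
for every Fuchsian group $\Gamma$, every $\Gamma$-compatible $h$, and every $\Gamma$-current $\nu$.
\end{theorem}

Second, it computes the norm of a quadratic differential. Let $Q(\Gamma)$ be the space of $\Gamma$-invariant holomorphic quadratic differentials $\varphi$ on $\D$ with $\|\varphi\|=\int_{\D/\Gamma}|\varphi|<\infty$. Replacing each horizontal trajectory of $\varphi$ by the geodesic with the same endpoints produces a $\Gamma$-current $\nu_\varphi$ (the details are in Section \ref{sec-straight}).

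\begin{theorem}\label{thm-norm}
There is an absolute constant $C_2\ge1$ such that
$$
C_2^{-1}\|\varphi\|\le\En_\Gamma(\nu_\varphi)\le C_2\|\varphi\|
$$
for every torsion free Fuchsian group $\Gamma$ and every non-zero $\varphi\in Q(\Gamma)$.
\end{theorem}

\begin{remark}
Minsky \cite{Minsky} gave a formula for extremal length up to constants that depend on the topology of the surface. \v{S}ari\'c \cite{Saric-1}, \cite{Saric-2} studied the laminations $\nu_\varphi$ on infinite surfaces, and characterised them by square summable intersection numbers when the surface has a bounded pants decomposition. Theorem \ref{thm-norm} is of the same kind. What we need from it is that the constant does not depend on the surface.
\end{remark}

\subsection{Pseudo-Anosov maps}
The second assertion of Theorem \ref{thm-main} comes from the following computation.

\begin{theorem}\label{thm-pA}
Let $\Gamma$ be cocompact and torsion free. Let $h$ be the boundary map of a lift of a pseudo-Anosov homeomorphism of $\D/\Gamma$ with stretch factor $\lambda$. There are constants $c,b>0$, depending on $h$, such that for all $n\ge1$
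$$
c^{-1}\lambda^{2n}\le K_\Gamma(h^n)\le c\lambda^{2n},
\qquad
c^{-1}\lambda^{n}\le K(h^n)\le c\,n^b\lambda^{n}.
$$
\end{theorem}

So $h$ has translation length $\log\lambda$ on $\T(\Gamma)$, and stable translation length $\frac12\log\lambda$ on $\T(1)$. Along pseudo-Anosov axes, the contraction found by McMullen is asymptotically a contraction by exactly one half.

\subsection{Two consequences}
The first consequence concerns an arbitrary covering of surfaces.

\begin{corollary}\label{cor-metric}
Let $\Gamma_1<\Gamma$ be Fuchsian groups. Then $\tau_{\Gamma_1}\le\tau_\Gamma\le2\tau_{\Gamma_1}+C$ on $\T(\Gamma)$, where $C$ is an absolute constant. The factor $2$ is optimal when $\Gamma_1$ is trivial and $\Gamma$ is a closed surface group.
\end{corollary}

\begin{proof}
We have $\tau\le\tau_{\Gamma_1}\le\tau_\Gamma$. Now apply Theorem \ref{thm-main} to the map $h_2h_1^{-1}$ and the group $\Gamma^{h_1}$, where $h_1,h_2$ represent two points of $\T(\Gamma)$.
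\end{proof}

A rule $\Ex$ which assigns a quasiconformal extension to every quasisymmetric map is \textsl{conformally natural} if $\Ex(AhB)=A\Ex(h)B$ for all $A,B\in\Mob$. The Douady--Earle extension is the standard example.

\begin{corollary}\label{cor-natural}
There is a conformally natural extension with $K(\Ex(h))\le CK(h)^2$ for all $h$, where $C$ is an absolute constant. No conformally natural extension satisfies such a bound with an exponent smaller than $2$.
\end{corollary}

The rule we produce is defined by making choices, and we do not claim that it is continuous.

\subsection{Outline}
We never write down an equivariant extension. Instead we take the extremal one, which after a perturbation is a Teichm\"uller map, and estimate its dilatation. This dilatation equals the ratio of the norms of the terminal and initial quadratic differentials. By Theorem \ref{thm-norm} it is comparable to $\En_{\Gamma^h}(h_*\nu)/\En_\Gamma(\nu)$ for a suitable current $\nu$, and this quotient depends only on the boundary map $h$.

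To prove Theorem \ref{thm-energy} we attach to $h$ a relation $\Rel_h\subset\D\times\D$, defined by harmonic measures. It is equivariant because it is built from $h$ alone. The density of $h_*\nu$ at $y$ is bounded by the integral of the density of $\nu$ over the points related to $y$. The two families of fibres of $\Rel_h$ have areas $O(M(h))$ and $O(M(h^{-1}))$, so Schur's test applies on the quotient surfaces.

For a pseudo-Anosov map the fibres have area of order $\lambda^n$, and Schur's test is sharp on the closed surface. On the disc it is not. There the corresponding operator is a convolution on the fundamental group of the mapping torus, and Haagerup's inequality bounds its norm by roughly $\lambda^{n/2}$. This accounts for the factor one half.

\subsection{Organization}
Section \ref{sec-prelim} collects the classical results we use. In Section \ref{sec-main} we deduce Theorems \ref{thm-quad} and \ref{thm-main} from Theorems \ref{thm-energy}, \ref{thm-norm} and \ref{thm-pA}. These three theorems are proved in Sections \ref{sec-relation}, \ref{sec-straight} and \ref{sec-pA}. Corollary \ref{cor-natural} is proved in Section \ref{sec-natural}.

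\section{Moduli, extremal maps and trajectories}\label{sec-prelim}

We write $B(x,r)$ for the open hyperbolic ball, and $v(r)$ for its area. An integral over $\D/\Gamma$ means an integral over a fundamental domain. By $\omega_x$ we denote the harmonic measure on $\pt\D$ seen from $x$. Harnack's inequality reads
\begin{equation}\label{eq-harnack}
\omega_x\ge e^{-d(x,x')}\omega_{x'}.
\end{equation}

\begin{lemma}\label{lemma-unfold}
Let $\theta:\Gamma\to\Gamma'$ be an isomorphism of Fuchsian groups. Let $\Phi:\D\times\D\to[0,\infty]$ be measurable, with $\Phi(gx,\theta(g)y)=\Phi(x,y)$ for all $g\in\Gamma$. Then
$$
\int_{\D/\Gamma}\Big(\int_\D\Phi(x,y)\,dy\Big)dx=\int_{\D/\Gamma'}\Big(\int_\D\Phi(x,y)\,dx\Big)dy.
$$
\end{lemma}

\begin{proof}
Let $P$ and $P'$ be fundamental domains. The left side is the sum over $g\in\Gamma$ of the integrals of $\Phi$ over $P\times\theta(g)P'$. Each term equals the integral over $g^{-1}P\times P'$, and these add up to the right side.
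\end{proof}

\subsection{Moduli}
Let $A$ have endpoints $a,b$, and let $B$ have endpoints $c,d$, where $a,b,c,d$ are in cyclic order. Then $\Mod(A,B)$ is an increasing function of the cross-ratio
$$
\chi(A,B)=\frac{|a-b|\,|c-d|}{|b-c|\,|d-a|}.
$$
It equals $1$ when $\chi=1$, and it is $O(1+\log\chi)$ when $\chi\ge1$. The two complementary arcs have the reciprocal modulus, and a $K$-quasiconformal map changes moduli by a factor of at most $K$ (see \cite{Ahlfors}). It follows that
\begin{equation}\label{eq-MK}
1\le M(h)\le K(h),\qquad 1\le M(h^{-1})\le K(h).
\end{equation}

\subsection{Extremal maps}
The $K$-quasiconformal maps of $\D$ with given boundary values form a compact family under uniform convergence on $\overline\D$. By \cite{Tukia} or \cite{D-E}, every $\Gamma$-compatible $h$ has an equivariant extension. So $K_\Gamma(h)$ is finite, and it is attained.

An equivariant map $f$ is a \textsl{Teichm\"uller map} if its Beltrami coefficient is $k\overline\varphi/|\varphi|$, where $0<k<1$ and $0\ne\varphi\in Q(\Gamma)$. There is then a terminal differential $\psi\in Q(\Gamma^h)$ such that, in the natural coordinates of $\varphi$ and $\psi$, the map is
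\begin{equation}\label{eq-affine}
s+it\mapsto K(f)\,s+it.
\end{equation}

The next statement is Teichm\"uller's existence theorem when $\T(\Gamma)$ has finite dimension. In general it combines Strebel's frame mapping theorem with Lakic's theorem that Strebel points are dense (see \cite{Lakic} and \cite[Chapter 4]{G-L}).

\begin{theorem}\label{thm-dense}
Let $\Gamma$ be torsion free, and suppose that $\T(\Gamma)$ is not a point. Then the boundary maps of Teichm\"uller maps are dense in $(\T(\Gamma),\tau_\Gamma)$.
\end{theorem}

We also need the criterion of Hamilton, Krushkal, Reich and Strebel (see \cite[Chapter 6]{Gardiner}). For any Fuchsian group $\Gamma$, an equivariant extension $f$ of $h$ with Beltrami coefficient $\mu$ has $K(f)=K_\Gamma(h)$ if and only if
$$
\sup\Big\{\Big|\int_{\D/\Gamma}\mu\varphi\Big|:\varphi\in Q(\Gamma),\ \|\varphi\|\le1\Big\}=\|\mu\|_\infty.
$$

\begin{lemma}\label{lemma-index}
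If $\Gamma_1$ has finite index in $\Gamma$, then $K_{\Gamma_1}(h)=K_\Gamma(h)$ for every $\Gamma$-compatible $h$.
\end{lemma}

\begin{proof}
Let $f$ be extremal for $\Gamma$. We have $Q(\Gamma)\subset Q(\Gamma_1)$, and passing from $\Gamma$ to $\Gamma_1$ multiplies both $\int\mu\varphi$ and $\|\varphi\|$ by the index. So $f$ satisfies the criterion for $\Gamma_1$.
\end{proof}

\begin{lemma}\label{lemma-union}
Let $\Gamma_1<\Gamma_2<\cdots$ be Fuchsian groups with which $h$ is compatible, and suppose that $K_{\Gamma_n}(h)\le K$ for all $n$. Then $h$ has a $K$-quasiconformal extension which is equivariant under the closure of $\bigcup_n\Gamma_n$ in $\Mob$.
\end{lemma}

\begin{proof}
Take a limit $f$ of extremal maps for the groups $\Gamma_n$. The identity $fgf^{-1}=hgh^{-1}$ holds for $g\in\bigcup_n\Gamma_n$, and it passes to the closure by continuity.
\end{proof}

\subsection{Trajectories}
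Let $\varphi\ne0$ be a holomorphic quadratic differential on $\D$. A trajectory is \textsl{regular} if it does not run into a zero of $\varphi$. All but countably many horizontal trajectories are regular. By Teichm\"uller's lemma, two points of $\D$ are joined by at most one $\varphi$-geodesic \cite[Section 14]{Strebel}. Hence trajectories are simple non-closed arcs, and a horizontal trajectory meets a vertical one at most once. The following theorem is due to Marden and Strebel \cite{M-S} (for the trivial group see also \cite[Section 19]{Strebel}).

\begin{theorem}\label{thm-ends}
Let $\Gamma$ be torsion free and $0\ne\varphi\in Q(\Gamma)$. Each regular trajectory of $\varphi$ in $\D$ converges in each of its two directions to a point of $\pt\D$, and these two points are distinct.
\end{theorem}

\section{Proof of Theorem \ref{thm-quad} and Theorem \ref{thm-main}}\label{sec-main}

In this section we assume Theorems \ref{thm-energy} and \ref{thm-norm}.

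\begin{definition}
For a $\Gamma$-compatible $h$, let $S_\Gamma(h)$ be the least number $S\ge1$ such that $\En_{\Gamma^h}(h_*\nu)\le S\,\En_\Gamma(\nu)$ for every $\Gamma$-current $\nu$.
\end{definition}

We may assume that $C_1\ge1$. Then Theorem \ref{thm-energy} says that
\begin{equation}\label{eq-SM}
S_\Gamma(h)\le C_1M(h)M(h^{-1}).
\end{equation}

\begin{lemma}\label{lemma-KS}
If $\Gamma$ is torsion free, then $K_\Gamma(h)\le8C_1C_2^2\,S_\Gamma(h)$ for every $\Gamma$-compatible $h$.
\end{lemma}

\begin{proof}
Suppose first that $h$ is the boundary map of a Teichm\"uller map $f$, with initial differential $\varphi$ and terminal differential $\psi$. By (\ref{eq-affine}), $f$ sends the horizontal trajectories of $\varphi$ to those of $\psi$, and it preserves their transverse measure. Since $f$ is a homeomorphism of $\overline\D$, we get $h_*\nu_\varphi=\nu_\psi$. Also $\|\psi\|=K(f)\|\varphi\|$. Two applications of Theorem \ref{thm-norm} give
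$$
K(f)\|\varphi\|\le C_2\En_{\Gamma^h}(\nu_\psi)\le C_2S_\Gamma(h)\En_\Gamma(\nu_\varphi)\le C_2^2S_\Gamma(h)\|\varphi\|.
$$
Thus $K_\Gamma(h)\le C_2^2S_\Gamma(h)$ in this case.

Now let $h$ be arbitrary. If $\T(\Gamma)$ is a point, then $K_\Gamma(h)=1$ and there is nothing to prove. Otherwise, Theorem \ref{thm-dense} provides a $\Gamma^h$-compatible map $u$ with $K_{\Gamma^h}(u)\le2$, such that $uh$ is the boundary map of a Teichm\"uller map. By (\ref{eq-MK}) and (\ref{eq-SM}) we have $S_{\Gamma^h}(u)\le4C_1$. Therefore
$$
K_\Gamma(h)\le2K_\Gamma(uh)\le2C_2^2S_\Gamma(uh)\le2C_2^2S_{\Gamma^h}(u)S_\Gamma(h)\le8C_1C_2^2S_\Gamma(h).\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{thm-quad}}
Set $C=8C_1^2C_2^2$. For torsion free groups the theorem follows from Lemma \ref{lemma-KS} and (\ref{eq-SM}). A finitely generated Fuchsian group has a torsion free subgroup of finite index by Selberg's lemma, so Lemma \ref{lemma-index} covers these groups with the same constant. Every Fuchsian group is an increasing union of finitely generated subgroups, and Lemma \ref{lemma-union} completes the proof.

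\subsection{Proof of Theorem \ref{thm-main}}
The inequality follows from Theorem \ref{thm-quad} and (\ref{eq-MK}). For the second assertion we use Theorem \ref{thm-pA}, whose proof relies only on this inequality and on Lemma \ref{lemma-KS}. Every closed hyperbolic surface has a pseudo-Anosov homeomorphism. If $h$ is the boundary map of one of its lifts and $p<2$, then Theorem \ref{thm-pA} gives $K_\Gamma(h^n)/K(h^n)^p\to\infty$.

\section{The relation $\Rel_h$}\label{sec-relation}

In this section we prove Theorem \ref{thm-energy}.

\begin{definition}
We say that $(x,y)\in\Rel_h$ if some four points divide $\pt\D$ into consecutive closed arcs $I_1,I_2,I_3,I_4$ such that the four numbers
$$
\omega_x(I_1),\qquad\omega_y(hI_2),\qquad\omega_x(I_3),\qquad\omega_y(hI_4)
$$
are all greater than $\frac1{12}$.
\end{definition}

The set $\Rel_h$ is open in $\D\times\D$. If $h$ is $\Gamma$-compatible, then $\Rel_h$ is invariant under the maps $(x,y)\mapsto(gx,hgh^{-1}y)$, $g\in\Gamma$. Replacing the arcs $I_k$ by $hI_{k+1}$, with indices modulo $4$, shows that
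\begin{equation}\label{eq-sym}
(x,y)\in\Rel_h\iff(y,x)\in\Rel_{h^{-1}}.
\end{equation}

\subsection{The fibres are small}

\begin{claim}\label{claim-area}
For each $0<\eta<\frac12$ there is a constant $C(\eta)$ such that
$$
\Area\{z\in\D:\omega_z(A)\ge\eta,\ \omega_z(B)\ge\eta\}\le C(\eta)\big(1+\Mod(A,B)\big)
$$
for all disjoint closed arcs $A$ and $B$.
\end{claim}

\begin{proof}
Map $\D$ conformally onto the upper half plane so that $A=[1,r]$ and $B=[-r,-1]$, where $r>1$. The semicircles $|z|=t$, $1<t<r$, join $A$ to $B$. Hence $\log r\le\pi\Mod(A,B)$.

Let $z=te^{i\vartheta}$ belong to the set in question. The negative and positive half-lines have harmonic measures $\vartheta/\pi$ and $1-\vartheta/\pi$, so $\pi\eta\le\vartheta\le\pi-\pi\eta$. If $t\le\frac12$, then
$$
\eta\le\omega_z(A)\le\frac1\pi\int_1^\infty\frac{4t}{s^2}\,ds<3t.
$$
So $t\ge\eta/3$ in all cases. The isometry $z\mapsto-r/z$ interchanges $A$ and $B$, which gives $t\le3r/\eta$. The area element is $dt\,d\vartheta/(t\sin^2\vartheta)$, and so the area is at most $2\cot(\pi\eta)\big(\log r+2\log(3/\eta)\big)$.
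\end{proof}

\begin{lemma}\label{lemma-fibres}
There is an absolute constant $C_3$ such that
\begin{align*}
\Area\{y:(x,y)\in\Rel_h\}&\le C_3M(h)\qquad\ \ \text{for every }x\in\D,\\
\Area\{x:(x,y)\in\Rel_h\}&\le C_3M(h^{-1})\quad\text{for every }y\in\D.
\end{align*}
\end{lemma}

\begin{proof}
By (\ref{eq-sym}) it is enough to prove the first inequality, and we may assume that $x=0$. Divide $\pt\D$ into $48$ equal closed arcs $U_1,\dots,U_{48}$.

Let $(0,y)\in\Rel_h$, and let $I_1,\dots,I_4$ be as in the definition. Among the arcs that meet $I_2$ there is one, say $U_i$, with $\omega_y(hU_i)\ge\frac1{576}$. In the same way, some $U_j$ meets $I_4$ and has $\omega_y(hU_j)\ge\frac1{576}$. The arcs $I_1$ and $I_3$ have $\omega_0$-measure greater than $\frac4{48}$. So $U_i$ and $U_j$ are disjoint, and each of the two gaps between them has $\omega_0$-measure greater than $\frac2{48}$.

The chords spanning the gaps are therefore longer than the chords spanning $U_i$ and $U_j$. This means that $\chi(U_i,U_j)\le1$. Thus $\Mod(U_i,U_j)\le1$, and $\Mod(hU_i,hU_j)\le M(h)$.

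By Claim \ref{claim-area}, the points $y$ which lead to a given pair $(i,j)$ lie in a set of area at most $C(\frac1{576})(1+M(h))$. There are at most $48^2$ pairs, and $M(h)\ge1$.
\end{proof}

\subsection{The fibres meet the geodesics}

\begin{lemma}\label{lemma-meet}
Let $\gamma$ be a geodesic, and suppose that $d(y,h(\gamma))<1$. Then there is a point $x_0\in\gamma$ such that $(x,y)\in\Rel_h$ for every $x\in B(x_0,1)$.
\end{lemma}

\begin{proof}
Define a non-atomic probability measure on $\pt\D$ by $\mu(I)=\omega_y(hI)$. Let $J$ and $J'$ be the two arcs cut out by the endpoints of $\gamma$. Seen from any point of $h(\gamma)$, each of $hJ$ and $hJ'$ has harmonic measure $\frac12$. So (\ref{eq-harnack}) gives $\mu(J),\mu(J')\ge\frac1{2e}$.

Choose $x_0\in\gamma$ so that the geodesic perpendicular to $\gamma$ at $x_0$ divides $J$ into two arcs of equal $\mu$-measure. This perpendicular and $\gamma$ together divide $\pt\D$ into four arcs, each of $\omega_{x_0}$-measure $\frac14$. One of the two arcs in $J'$ has $\mu$-measure at least $\frac1{4e}$. Call it $I_2$. The opposite arc $I_4$ is one of the halves of $J$, so $\mu(I_4)\ge\frac1{4e}$ as well.

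Let $I_1$ and $I_3$ be the remaining arcs. For $x\in B(x_0,1)$, inequality (\ref{eq-harnack}) gives $\omega_x(I_1),\omega_x(I_3)\ge\frac1{4e}$. Since $4e<12$, we have $(x,y)\in\Rel_h$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-energy}}
Fix $y\in\D$, and let $\Rel^y=\{x:(x,y)\in\Rel_h\}$. If $d(y,h(\gamma))<1$, then by Lemma \ref{lemma-meet} the set $\{x\in\Rel^y:d(x,\gamma)<1\}$ has area at least $v(1)$. Integrating over $\gamma$ with respect to $\nu$, we obtain
$$
v(1)\,m_{h_*\nu}(y)\le\int_{\Rel^y}m_\nu(x)\,dx.
$$
The Cauchy--Schwarz inequality and Lemma \ref{lemma-fibres} now give
$$
v(1)^2\,m_{h_*\nu}(y)^2\le C_3M(h^{-1})\int_\D\one_{\Rel_h}(x,y)\,m_\nu(x)^2\,dx.
$$
Integrate this over $y\in\D/\Gamma^h$. The integrand on the right satisfies the hypothesis of Lemma \ref{lemma-unfold} with $\theta(g)=hgh^{-1}$. Using Lemma \ref{lemma-fibres} once more, we find
\begin{align*}
v(1)^2\,\En_{\Gamma^h}(h_*\nu)&\le C_3M(h^{-1})\int_{\D/\Gamma}m_\nu(x)^2\Area\{y:(x,y)\in\Rel_h\}\,dx\\
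&\le C_3^2M(h^{-1})M(h)\,\En_\Gamma(\nu).
\end{align*}
This proves the theorem.

\section{The current $\nu_\varphi$}\label{sec-straight}

Throughout this section $\Gamma$ is torsion free and $0\ne\varphi\in Q(\Gamma)$. Let $\rho$ be the ratio of the flat length element $|\varphi|^{1/2}$ to the hyperbolic length element. The function $\rho$ is $\Gamma$-invariant, the flat area element is $\rho(z)^2dz$, and $\|\varphi\|=\int_{\D/\Gamma}\rho^2$.

Let $\Lf$ be the set of regular horizontal trajectories in $\D$. Countably many vertical arcs suffice to meet all of them, and a trajectory meets each such arc at most once. Flat length on vertical arcs is preserved by sliding along horizontal trajectories. It therefore defines a $\sigma$-finite $\Gamma$-invariant measure $\sigma$ on $\Lf$. Fubini's theorem in natural coordinates gives
\begin{equation}\label{eq-coarea}
\int_\Lf\Big(\int_\ell w\,ds\Big)d\sigma(\ell)=\int_\D w(z)\rho(z)\,dz
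\end{equation}
for every Borel function $w\ge0$, where $ds$ is hyperbolic arc length.

\begin{definition}
For $\ell\in\Lf$, let $\wh\ell$ be the geodesic with the same endpoints as $\ell$ (see Theorem \ref{thm-ends}). We let $\nu_\varphi$ be the image of $\sigma$ under the map $\ell\mapsto\wh\ell$.
\end{definition}

We write $m_\varphi$ for the density of $\nu_\varphi$. The next lemma shows that $m_\varphi$ is finite almost everywhere, which implies that $\nu_\varphi$ is locally finite.

\subsection{The upper bound}

\begin{lemma}\label{lemma-upper}
There is an absolute constant $C_4$ such that $\En_\Gamma(\nu_\varphi)\le C_4\|\varphi\|$.
\end{lemma}

\begin{proof}
Almost every $z\in\D$ lies on some $\ell\in\Lf$. Let $p(z)$ be the point of $\wh\ell$ nearest to $z$. The map $p$ is measurable, and it commutes with $\Gamma$.

At distance $t$ from a geodesic, the nearest point projection onto that geodesic has derivative of norm $1/\cosh t\le2e^{-t}$. Moreover, $p$ maps $\ell$ onto $\wh\ell$, because the two curves have the same endpoints. Suppose that $d(x,\wh\ell)<1$. Then $\wh\ell\cap B(x,2)$ has length at least $2$, and so
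$$
1\le\int_\ell\one_{B(x,2)}(p(z))\,e^{-d(z,p(z))}\,ds(z).
$$
Integrating over $\Lf$ and using (\ref{eq-coarea}), we get
$$
m_\varphi(x)\le\int_\D\one_{B(x,2)}(p(z))\,e^{-d(z,p(z))}\rho(z)\,dz.
$$

Where the integrand is non-zero we have $d(z,p(z))\ge d(z,x)-2$. Also
$$
\int_\D e^{-2d(z,x)}\,dz=2\pi\int_0^\infty e^{-2t}\sinh t\,dt=\frac{2\pi}3.
$$
By the Cauchy--Schwarz inequality,
$$
m_\varphi(x)^2\le\frac{2\pi e^4}3\int_\D\one_{B(x,2)}(p(z))\,\rho(z)^2\,dz.
$$
Integrate over $x\in\D/\Gamma$ and apply Lemma \ref{lemma-unfold}. For fixed $z$, the points $x$ with $p(z)\in B(x,2)$ form a ball of radius $2$. We obtain the lemma with $C_4=\frac{2\pi}{3}e^4v(2)$.
\end{proof}

\subsection{The lower bound}
The vertical trajectories of $\varphi$ are the horizontal trajectories of $-\varphi$. The following lemma expresses the familiar fact that $\|\varphi\|$ is the intersection number of the two foliations.

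\begin{lemma}\label{lemma-lower}
We have $v(\tfrac12)\,\|\varphi\|\le\int_{\D/\Gamma}m_\varphi\,m_{-\varphi}$.
\end{lemma}

\begin{proof}
Almost every $z\in\D$ lies on a regular horizontal trajectory $\ell_z$ and on a regular vertical trajectory $\ell'_z$. Set
$$
W(z)=\{x\in\D:d(x,\wh{\ell_z})<1,\ d(x,\wh{\ell'_z})<1\}.
$$

The cross-cut $\ell_z$ divides $\D$ into two Jordan domains, and $\ell'_z$ crosses it transversally, exactly once. So if the four endpoints are distinct, then those of $\ell'_z$ separate those of $\ell_z$, and the two geodesics cross. If the endpoints are not distinct, then the two geodesics are asymptotic or equal. In every case some point lies within distance $\frac12$ of both. Hence $\Area W(z)\ge v(\frac12)$.

The map $z\mapsto(\ell_z,\ell'_z)$ is injective. Locally it carries the flat area $\rho(z)^2dz$ to the product of the two transverse measures. Therefore, for every $x\in\D$,
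$$
\int_\D\one_{W(z)}(x)\,\rho(z)^2\,dz\le m_\varphi(x)\,m_{-\varphi}(x).
$$
Integrating over $x\in\D/\Gamma$ and applying Lemma \ref{lemma-unfold}, we get
$$
\int_{\D/\Gamma}m_\varphi\,m_{-\varphi}\ge\int_{\D/\Gamma}\Area W(z)\,\rho(z)^2\,dz\ge v(\tfrac12)\|\varphi\|.\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{thm-norm}}
The upper bound is Lemma \ref{lemma-upper}. For the lower bound, combine Lemma \ref{lemma-lower}, the Cauchy--Schwarz inequality, and Lemma \ref{lemma-upper} for $-\varphi$:
$$
v(\tfrac12)^2\|\varphi\|^2\le\En_\Gamma(\nu_\varphi)\,\En_\Gamma(\nu_{-\varphi})\le C_4\|\varphi\|\,\En_\Gamma(\nu_\varphi).
$$
Dividing by $\|\varphi\|$ finishes the proof.

\section{Proof of Theorem \ref{thm-pA}}\label{sec-pA}

In this section, constants may depend on $h$, but never on $n$ or on the current $\nu$. We write $\lesssim$ for an inequality that holds up to such a constant.

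Changing the complex structure on the closed surface conjugates $h$ by a fixed compatible map. This changes $K(h^n)$ and $K_\Gamma(h^n)$ by bounded factors. So we may assume that the pseudo-Anosov map is affine for some $\varphi\in Q(\Gamma)$. Its lift $F:\D\to\D$, with boundary values $h$, then has the form
$$
s+it\mapsto\lambda s+i\lambda^{-1}t
$$
in natural coordinates. By Teichm\"uller's uniqueness theorem, $K_\Gamma(h^n)=\lambda^{2n}$. The inequality in Theorem \ref{thm-main} then gives $\lambda^n\lesssim K(h^n)$.

It remains to bound $K(h^n)$ from above. By Lemma \ref{lemma-KS} for the trivial group, it suffices to prove the following lemma. Here $\En$ denotes the energy for the trivial group, so the integral is taken over all of $\D$.

\begin{lemma}\label{lemma-pA}
There is $b>0$ such that $\En(h^n_*\nu)\lesssim n^b\lambda^n\,\En(\nu)$ for every $n\ge1$ and every locally finite measure $\nu$ on the space of geodesics.
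\end{lemma}

\subsection{Flat geodesics}
The flat metric of $\varphi$ on $\D$ is complete and CAT(0). Since $\Gamma$ is cocompact, it is quasi-isometric to the hyperbolic metric. Hence any two distinct points of $\pt\D$ are joined by a flat geodesic line. By the Morse lemma there is $r_0$ such that every such line is within hyperbolic Hausdorff distance less than $r_0$ of the hyperbolic geodesic with the same endpoints (see \cite[Chapter III.H]{B-H}).

A flat geodesic consists of straight segments which make angles of at least $\pi$ on both sides at the zeros of $\varphi$. Affine maps preserve this description, so $F$ sends flat geodesics to flat geodesics.

Fix $o\in\D$, and choose $r_1$ so that the balls $B(go,r_1)$, $g\in\Gamma$, cover $\D$. Let $P$ be the closure of $B(o,r_0+r_1+1)$.

\begin{definition}
We let $\Sigma_n$ be the set of all $s\in\Gamma$ such that $B(so,r_1)$ meets $F^{-n}(P)$.
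\end{definition}

\begin{claim}\label{claim-size}
We have $|\Sigma_n|\lesssim\lambda^n$.
\end{claim}

\begin{proof}
Cover $P$ by finitely many closed flat rectangles with horizontal and vertical sides, and with no zeros in their interiors. Cut each rectangle into $\lceil\lambda^n\rceil$ equal horizontal strips. The map $F^{-n}$ contracts the horizontal direction, and it expands the vertical direction by $\lambda^n$. So the image of each strip has bounded diameter, and it meets boundedly many of the balls $B(so,r_1)$.
\end{proof}

\subsection{The mapping torus}
Let $G$ be the group of homeomorphisms of $\D$ generated by $\Gamma$ and $F$. Then $G\cong\Gamma\rtimes\Z$ is the fundamental group of the mapping torus. By Thurston's hyperbolisation theorem \cite{Otal}, it is word hyperbolic. Fix a word length $|\cdot|$ on $G$.

\begin{claim}\label{claim-length}
We have $|s|\lesssim n$ for every $s\in\Sigma_n$.
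\end{claim}

\begin{proof}
Choose $z\in P$ with $F^{-n}(z)\in B(so,r_1)$. For $0\le k\le n$, choose $s_k\in\Gamma$ with $F^{-k}(z)\in B(s_ko,r_1)$, and with $s_n=s$. The element $s_0$ lies in a fixed finite set.

The element $u_k=s_{k+1}^{-1}F^{-1}s_k$ belongs to the coset $\Gamma F^{-1}$. It maps the point $s_k^{-1}F^{-k}(z)$ of $B(o,r_1)$ into $B(o,r_1)$. Since $\Gamma$ acts properly, only finitely many elements of this coset can send a point of $B(o,r_1)$ into $B(o,r_1)$. Thus $|u_k|$ is bounded. As $s_{k+1}=F^{-1}s_ku_k^{-1}$, the differences $|s_{k+1}|-|s_k|$ are bounded above.
\end{proof}

Word hyperbolic groups have the rapid decay property. This was proved by Haagerup \cite{Haagerup} for free groups, and by Jolissaint \cite{Jolissaint} and de la Harpe \cite{Harpe} in general. We use it in the following form. There are constants $c_0,b_0>0$ such that
\begin{equation}\label{eq-RD}
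\sum_{g\in G}\Big(\sum_{s\in\Sigma}a(gs)\Big)^2\le c_0(1+r)^{b_0}\,|\Sigma|\sum_{g\in G}a(g)^2
\end{equation}
for every function $a\ge0$ on $G$, and every set $\Sigma\subset G$ whose elements have length at most $r$.

\subsection{Proof of Lemma \ref{lemma-pA}}
For $g\in\Gamma$ set
\begin{align*}
a(g)&=\nu\{\gamma:d(go,\gamma)<r_0+r_1\},\\
a_n(g)&=\nu\{\gamma:d(go,h^n(\gamma))<r_1+1\}.
\end{align*}
On $B(go,r_1)$ the density of $h^n_*\nu$ is at most $a_n(g)$. Hence
\begin{equation}\label{eq-an}
\En(h^n_*\nu)\le v(r_1)\sum_{g\in\Gamma}a_n(g)^2.
\end{equation}
Every geodesic counted by $a(g)$ contains the centre of a unit ball which lies in $B(go,r_0+r_1+1)$. So $v(1)a(g)$ is at most the integral of $m_\nu$ over $B(go,r_0+r_1+1)$. These balls have bounded overlap, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-a}
\sum_{g\in\Gamma}a(g)^2\lesssim\En(\nu).
\end{equation}

Now let $g\in\Gamma$, and put $g_n=F^ngF^{-n}\in\Gamma$. Let $\gamma$ be counted by $a_n(g_n)$, and let $\alpha$ be a flat geodesic with the same endpoints as $\gamma$. Then $F^n(\alpha)$ is a flat geodesic with the same endpoints as $h^n(\gamma)$, so it meets $g_nP$. It follows that $\alpha$ meets $F^{-n}(g_nP)=gF^{-n}(P)$. Therefore $\alpha$ meets $B(gso,r_1)$ for some $s\in\Sigma_n$, and $\gamma$ is counted by $a(gs)$. We have shown that
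$$
a_n(g_n)\le\sum_{s\in\Sigma_n}a(gs).
$$

The map $g\mapsto g_n$ is a bijection of $\Gamma$. Extend $a$ by zero to $G$, and apply (\ref{eq-RD}) together with Claims \ref{claim-size} and \ref{claim-length}. This yields
$$
\sum_{g\in\Gamma}a_n(g)^2\lesssim n^{b_0}\lambda^n\sum_{g\in\Gamma}a(g)^2.
$$
The lemma follows from (\ref{eq-an}) and (\ref{eq-a}). This completes the proof of Theorem \ref{thm-pA}.

\section{Proof of Corollary \ref{cor-natural}}\label{sec-natural}

If $\Ex$ is conformally natural and $h$ is $\Gamma$-compatible, then $\Ex(h)$ is equivariant, and so $K(\Ex(h))\ge K_\Gamma(h)$. The second assertion of the corollary therefore follows from Theorem \ref{thm-main}.

For the first assertion, consider the closed subgroup
$$
H_h=\{g\in\Mob:hgh^{-1}\in\Mob\}.
$$
Let $C\ge1$ be the constant from Theorem \ref{thm-main}.

\begin{claim}\label{claim-stab}
Every quasisymmetric $h$ has an $H_h$-equivariant extension of dilatation at most $CK(h)^2$.
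\end{claim}

\begin{proof}
If $H_h$ is discrete, this is Theorem \ref{thm-main}.

Suppose that $H_h$ contains an elliptic or parabolic one-parameter group. Its conjugate by $h$ is a one-parameter group of the same type. After composing with M\"obius maps on both sides, we have either $h(e^{it}z)=e^{it}h(z)$ on the circle, or $h(s+t)=h(s)+\kappa t$ on the real line for some $\kappa>0$. In both cases $h$ is M\"obius, and we extend it conformally.

In the remaining case, the identity component of $H_h$ is conjugate to the group of dilations $z\mapsto e^tz$ of the upper half plane. Then $H_h$ is conjugate either to this group, or to the group generated by it and $z\mapsto-1/z$. So $H_h$ is the closure of an increasing union of cyclic or infinite dihedral Fuchsian groups. Apply Theorem \ref{thm-main} and Lemma \ref{lemma-union}.
\end{proof}

Choose one map $h$ in each double coset $\Mob h\Mob$, and an extension $f$ of it as in Claim \ref{claim-stab}. Define $\Ex(AhB)=AfB$ for $A,B\in\Mob$. If $AhB=h$, then $B\in H_h$ and $A^{-1}=hBh^{-1}$, so $AfB=f$. Hence $\Ex$ is well defined. It is conformally natural, and it satisfies the required bound.

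\section{The appendix: Quadrilaterals and a simple earthquake}

We check that Theorem \ref{thm-quad} is sharp for the trivial group. For $T\ge1$, let $h_T$ be the homeomorphism of $\R\cup\{\infty\}$ given by $h_T(s)=s$ for $s\le0$, and $h_T(s)=e^Ts$ for $s\ge0$. The lower bound below is the classical length-area argument for a shear of a strip; we include it for completeness.

\begin{proposition}
We have $K(h_T)\ge T^2/\pi^2$, while $M(h_T)$ and $M(h_T^{-1})$ are at most an absolute constant times $T$.
\end{proposition}

\begin{proof}
The map $h_T$ fixes $\infty$, and it multiplies the distance between any two real points by a number in $[1,e^T]$. So $h_T$ and $h_T^{-1}$ change cross-ratios by a factor of at most $e^{2T}$. This gives the bounds on $M$.

Use the logarithm to pass from the upper half plane to the strip $\R\times(0,\pi)$. A $K$-quasiconformal extension of $h_T$ becomes a map $f$ of the strip, which translates the lower side by $T$ and fixes the upper side pointwise. The maps $z\mapsto f(z+t)-t$, $t\in\R$, are $K$-quasiconformal and have the same boundary values. By compactness there is $L_0$ such that $|\Real f(z)-\Real z|\le L_0$ throughout the strip.

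The image of each vertical cross-cut has length at least $T$. Integrating over the rectangle $[0,L]\times(0,\pi)$, and using the Cauchy--Schwarz inequality, we obtain
$$
(TL)^2\le\Big(\iint|f_y|\Big)^2\le\pi L\iint|f_y|^2\le\pi L\cdot K\pi(L+2L_0).
$$
Letting $L\to\infty$ gives $K\ge T^2/\pi^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ahlfors} L. Ahlfors, \textsl{Lectures on Quasiconformal Mappings}, second edition, University Lecture Series 38, Amer. Math. Soc., 2006.

\bibitem{A-H} J. M. Anderson and A. Hinkkanen, \textsl{Quadrilaterals and extremal quasiconformal extensions}, Comment. Math. Helv. 70 (1995), 455--474.

\bibitem{B-A} A. Beurling and L. Ahlfors, \textsl{The boundary correspondence under quasiconformal mappings}, Acta Math. 96 (1956), 125--142.

\bibitem{Bonahon} F. Bonahon, \textsl{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988), 139--162.

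\bibitem{B-H} M. Bridson and A. Haefliger, \textsl{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{C-R} Y.-E. Choi and K. Rafi, \textsl{Comparison between Teichm\"uller and Lipschitz metrics}, J. London Math. Soc. 76 (2007), 739--756.

\bibitem{D-E} A. Douady and C. Earle, \textsl{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986), 23--48.

\bibitem{Gardiner} F. Gardiner, \textsl{Teichm\"uller Theory and Quadratic Differentials}, Wiley, 1987.

\bibitem{G-L} F. Gardiner and N. Lakic, \textsl{Quasiconformal Teichm\"uller Theory}, Math. Surveys and Monographs 76, Amer. Math. Soc., 2000.

\bibitem{Haagerup} U. Haagerup, \textsl{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979), 279--293.

\bibitem{Harpe} P. de la Harpe, \textsl{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris S\'er. I 307 (1988), 771--774.

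\bibitem{H-M} J. Hu and O. Muzician, \textsl{Cross-ratio distortion and Douady--Earle extension: I. A new upper bound on quasiconformality}, J. London Math. Soc. 86 (2012), 387--406.

\bibitem{Jolissaint} P. Jolissaint, \textsl{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990), 167--196.

\bibitem{Lakic} N. Lakic, \textsl{Strebel points}, in Lipa's Legacy, Contemp. Math. 211, Amer. Math. Soc., 1997, 417--431.

\bibitem{Lehtinen} M. Lehtinen, \textsl{The dilatation of Beurling--Ahlfors extensions of quasisymmetric functions}, Ann. Acad. Sci. Fenn. Ser. A I Math. 8 (1983), 187--191.

\bibitem{Lehto} O. Lehto, \textsl{Univalent Functions and Teichm\"uller Spaces}, Graduate Texts in Math. 109, Springer, 1987.

\bibitem{M-S} A. Marden and K. Strebel, \textsl{On the ends of trajectories}, in Differential Geometry and Complex Analysis, Springer, 1985, 195--204.

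\bibitem{McMullen} C. McMullen, \textsl{Amenability, Poincar\'e series and quasiconformal maps}, Invent. Math. 97 (1989), 95--127.

\bibitem{Minsky} Y. Minsky, \textsl{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. 83 (1996), 249--286.

\bibitem{Otal} J.-P. Otal, \textsl{Le th\'eor\`eme d'hyperbolisation pour les vari\'et\'es fibr\'ees de dimension 3}, Ast\'erisque 235, 1996.

\bibitem{Saric-1} D. \v{S}ari\'c, \textsl{The heights theorem for infinite Riemann surfaces}, Geom. Dedicata 216 (2022).

\bibitem{Saric-2} D. \v{S}ari\'c, \textsl{Quadratic differentials and foliations on infinite Riemann surfaces}, Duke Math. J. 173 (2024).

\bibitem{Strebel} K. Strebel, \textsl{Quadratic Differentials}, Springer, 1984.

\bibitem{Thurston} W. Thurston, \textsl{Earthquakes in two-dimensional hyperbolic geometry}, in Low-dimensional Topology and Kleinian Groups, London Math. Soc. Lecture Note Ser. 112, Cambridge Univ. Press, 1986, 91--112.

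\bibitem{Tukia} P. Tukia, \textsl{Quasiconformal extension of quasisymmetric mappings compatible with a M\"obius group}, Acta Math. 154 (1985), 153--193.

\end{thebibliography}

\end{document}
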